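\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\MacP}{\mathrm{MacP}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\pic}{\mathrm{pic}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Z}{\mathbb Z}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Homotopy sphere representations and the image of $J$ for oriented matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For any rank $r$ oriented matroid $M$ we construct homotopy $(rd-1)$-spheres that stand in for the tensor product of $M$ with an alternating oriented matroid of rank $d$. They are functorial for weak maps. We use them to show that a spherical fibration over a sphere comes stably from a matroid bundle if and only if it comes stably from a vector bundle. As a consequence, some PL manifolds have no matroid structure, and matroid structures distinguish any two homotopy spheres that differ modulo boundaries of parallelizable manifolds.
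\end{abstract}

Folkman and Lawrence (\cite{FL}) attached a sphere to every oriented matroid. Swartz (\cite{Sw}) and Anderson (\cite{An}) showed that every matroid can be represented by homotopy spheres, and Engstr\"om (\cite{En}) and Stamps (\cite{St}) gave representations on which weak maps act. For oriented matroids, the action of weak maps has global consequences. It lets one attach a spherical fibration to each of MacPherson's \emph{matroid bundles} (\cite{Mac}, \cite{AD}).

Matroid bundles were introduced as a combinatorial substitute for vector bundles, in the hope that they would retain some of the smooth structure of a manifold. Spherical fibrations over spheres test this hope. Stably, such fibrations form the stable homotopy groups $\pi_k^s$. The PL bundles account for a subgroup of index at most $2$, while vector bundles account only for the image of the $J$-homomorphism. Anderson and Davis (\cite{AD}) showed that matroid bundles account for \emph{at least} the image of $J$. We prove that they account for \emph{nothing more}, in every rank and every degree (Theorem~\ref{thm:main}). It follows that matroid bundles detect every exotic sphere that does not bound a parallelizable manifold (Corollary~\ref{cor:exotic}).

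Both statements would follow if the classifying space for matroid bundles, the MacPhersonian, were homotopy equivalent to the Grassmannian. That equivalence was proved in rank $2$ by Babson (\cite{Ba}) and in rank $3$ by Dobbins (\cite{Do}). A proof for all ranks was withdrawn (\cite{Bi}), and several related conjectures are false (\cite{Li}, \cite{GK}). We neither prove nor assume it.

Our starting point is the lesson of \cite{Sw} and \cite{An} that a homotopy sphere may exist where the geometric object does not. Tensor products of matroids need not exist (\cite{LV}). We show that a homotopy sphere for the tensor product does exist when one factor is alternating. The symmetries of that factor impose relations on the fibration of a matroid bundle, and these relations exclude everything outside the image of $J$. The idea that relations among permutation representations kill chromatic heights above $1$ comes from the proof of Mitchell's vanishing theorem by Clausen, Mathew, Naumann and Noel (\cite{CMNN}). Our use of the Bousfield--Kuhn functor on units follows Rezk (\cite{Re}).

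\section{Oriented matroids background}

Let $E$ be a finite set. We order $\{+,0,-\}^E$ componentwise, with $0<+$ and $0<-$. The \textbf{composition} $X\circ Y$ agrees with $X$ where $X$ is nonzero and with $Y$ elsewhere. We describe an oriented matroid $M$ on $E$ by its set $V^*(M)\subseteq\{+,0,-\}^E$ of \textbf{covectors}, which is closed under negation and composition. See \cite{BLSWZ} for the axioms. The geometric realization of a poset $P$ is denoted $\|P\|$.

If $M$ has rank $r$, then by \cite{FL} the poset $V^*(M)-\{0\}$ is the face poset of a regular cell decomposition of $S^{r-1}$, cut out by oriented pseudospheres. We need one standard fact about intersections of their closed sides.

\begin{lemma}\label{lem:ball} (cf.\ Sections 4.3 and 5.1 in \cite{BLSWZ})
Let $Z\in V^*(M)$, and let $D\subseteq E$ be a nonempty set on which $Z$ does not vanish. The nonzero covectors $X$ with $X(e)\in\{0,Z(e)\}$ for all $e\in D$ are the cells of a ball.
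\end{lemma}

There is a \textbf{weak map} $M\leadsto M'$ if each covector of $M'$ lies below a covector of $M$.

\begin{thm}\label{thm:weak} (\cite{An01})
If $M\leadsto M'$ and the ranks are equal, there is a poset map $V^*(M)-\{0\}\to V^*(M')-\{0\}$ that sends each $X$ to a covector $\le X$ and is a homotopy equivalence.
\end{thm}

\section{Matroid bundles}

\begin{defn}
The \textbf{MacPhersonian} $\MacP(r,n)$ is the poset of rank $r$ oriented matroids on $[n]$, with $M\ge M'$ when $M\leadsto M'$. Adding loops gives the union $\MacP(r,\infty)$. A rank $r$ \textbf{matroid bundle} over a finite complex is a map from that complex to $\|\MacP(r,\infty)\|$, up to homotopy.
\end{defn}

Let $BG$ be the classifying space for stable spherical fibrations, so that $\pi_{k+1}BG=\pi_k^s$ for $k\ge1$. The image of $\pi_{k+1}BO\to\pi_{k+1}BG$ is denoted $\im J$.

\begin{thm}\label{thm:AD} (\cite{AD})
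The pairs $(M,X)$ with $X\in V^*(M)-\{0\}$, ordered componentwise, form a spherical quasifibration over $\|\MacP(r,\infty)\|$. Let $\sigma:\|\MacP(r,\infty)\|\to BG$ classify it stably. There is a map $\mu:BO(r)\to\|\MacP(r,\infty)\|$ such that $\sigma\mu$ classifies the sphere bundle of the universal vector bundle.
\end{thm}

Our main result is the following.

\begin{thm}\label{thm:main}
For all $r\ge 1$ and $k\ge1$, the image of
$$\sigma_*:\pi_{k+1}\|\MacP(r,\infty)\|\to\pi_k^s$$
is contained in $\im J$. It equals $\im J$ if $r>k$.
\end{thm}

The second statement follows from the first and Theorem~\ref{thm:AD}. The first is proved in Section~\ref{sec:J}.

\section{The construction}

Throughout this section $M$ is a rank $r$ oriented matroid on $E$, and $F$ is a finite subset of $\mathbb R$.

\begin{defn}
Let $d\ge0$. A sign vector $y\in\{+,0,-\}^F$ is \textbf{$d$-admissible} if some real polynomial of degree less than $d$ has sign $y(f)$ at every $f$ with $y(f)\ne0$.

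Let $Q_d(M,F)$ be the poset of $E\times F$ sign matrices whose columns are covectors of $M$ and whose rows are $d$-admissible.
\end{defn}

Only $0$ is $0$-admissible. For $d\ge1$, a vector is $d$-admissible exactly when its nonzero entries change sign at most $d-1$ times. These are the vectors lying below covectors of the alternating oriented matroid of rank $d$.

The poset $V^*(M)^F-\{0\}$ is the face poset of the join of $|F|$ copies of the sphere of $M$. Since $Q_d(M,F)$ is a lower order ideal, $Q_d(M,F)-\{0\}$ is a subcomplex of this join.

\medskip
\noindent{\bf Example.} Let $d=2$ and $F=\{0,1,2,3\}$, and put $v_t=(\cos\frac{\pi t}{4},\sin\frac{\pi t}{4})$. Then $y$ is $2$-admissible exactly when the vectors $y(t)v_t$ with $y(t)\neq 0$ lie in an open half-plane. If $M$ has rank $1$ and one element, $Q_2(M,F)-\{0\}$ is a ring of eight tetrahedra, each spanned by four consecutive vertices of the octagon $\{\pm v_t\}$.

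\begin{thm}\label{thm:tensor}
Let $B\subseteq F$ with $|B|=d$. Adding zero columns gives a homotopy equivalence
$$V^*(M)^B-\{0\}\hookrightarrow Q_d(M,F)-\{0\}.$$
In particular, $Q_d(M,F)-\{0\}\simeq S^{rd-1}$.
\end{thm}

\begin{proof}
A row supported on $B$ is $d$-admissible, so the inclusion is defined. We use induction on $d$. For $d=0$ both posets are empty.

Let $d\geq 1$, choose $t\in B$, and put $F'=F-\{t\}$. Call a $d$-admissible vector $y$ on $F'$ \textbf{loose} if it remains $d$-admissible when either nonzero sign is placed at $t$. Otherwise call it \textbf{tight}. List $F'$ as $f_1,f_2,\ldots$ in order of nondecreasing distance from $t$. We make two observations.

\begin{enumerate}
\item[(a)] The vector $y$ is loose if and only if $f\mapsto \mathrm{sign}(f-t)\,y(f)$ is $(d-1)$-admissible. Indeed, if two polynomials realize $y$ and have opposite signs at $t$, then a positive combination of them realizes $y$ and vanishes at $t$. Conversely, a polynomial that realizes $y$ and vanishes at $t$ can be perturbed by a small constant of either sign.
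\item[(b)] If $y$ is tight, then $y\neq0$, and the one nonzero sign allowed at $t$ is the first nonzero term of $y(f_1),y(f_2),\ldots$. Indeed, copying the nearest nonzero entry creates no new sign change.
\end{enumerate}

Write an element of $Q_d(M,F)$ as $(Y,X)$, where $X$ is column $t$ and $Y\in Q_d(M,F')$. Let $Q'$ be the set of $Y$ whose rows are all loose. By (a), negating the columns to the left of $t$ identifies $Q'$ with $Q_{d-1}(M,F')$. This identification preserves $V^*(M)^{B-\{t\}}$. Apply the induction hypothesis and take the join with the sphere of $M$. We find that
$$V^*(M)^B-\{0\}\hookrightarrow (Q'\times V^*(M))-\{0\}$$
is a homotopy equivalence.

Now let $Y\in Q_d(M,F')-Q'$. Let $D\neq\emptyset$ be its set of tight rows, and let $Z=Y_{f_1}\circ Y_{f_2}\circ\cdots$ be the composition of its columns. Then $Z$ is a covector. By (b), $Z$ does not vanish on $D$, and $(Y,X)\in Q_d(M,F)$ exactly when $X$ is a covector with $X(e)\in\{0,Z(e)\}$ for all $e\in D$. By Lemma~\ref{lem:ball}, the nonzero such $X$ form a ball $K_Y$.

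Let $\bar Y$ be the closed cell of $Y$. We pass from $(Q'\times V^*(M))-\{0\}$ to $Q_d(M,F)-\{0\}$ by attaching the joins $\bar Y*K_Y$, in order of increasing dimension of $\bar Y$. Each is attached along $\partial\bar Y*K_Y$. Both joins are contractible because $K_Y$ is, so each attachment is a homotopy equivalence.
\end{proof}

\section{Weak maps and symmetries}

\subsection{A functorial model}

We enlarge $Q_d(M,F)$ so that weak maps act by inclusions.

\begin{defn}
Let $1\le d\le|F|$. Let $P_d(F)$ be the poset of all $E\times F$ sign matrices with $d$-admissible rows. Let $U_d(M,F)$ consist of those in which some column is greater than or equal to a nonzero covector of $M$. Put
$$T_d(M,F)=\|P_d(F)\|\,/\,\|U_d(M,F)\|.$$
When $d=|F|=1$ we write $U(M)$ and $T(M)$.
\end{defn}

Since $P_d(F)$ has a least element, $T_d(M,F)$ is equivalent to the suspension of $\|U_d(M,F)\|$.

\begin{prop}\label{prop:functor}
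\begin{enumerate}
\item If $B\subseteq F$ and $|B|=d$, then $T_d(M,B)$ is the smash power $T(M)^{\wedge B}$, and $T_d(M,B)\to T_d(M,F)$ is a homotopy equivalence. Both spaces are equivalent to $S^{rd}$.
\item If $M\ge M'$ in $\MacP(r,n)$, then $U_d(M,F)\subseteq U_d(M',F)$. The resulting map $T_d(M,F)\to T_d(M',F)$ is a homotopy equivalence.
\item The family of spheres $T(M)$ over $\|\MacP(r,n)\|$ is stably classified by $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
For a sign vector $Y$, let $\phi_M(Y)$ be the composition of all covectors of $M$ that are $\le Y$. It is the largest such covector. Applied to each column, $\phi_M$ is a lowering poset map, and it retracts $U_d(M,F)$ onto $Q_d(M,F)-\{0\}$.

1. Every vector on $B$ is $d$-admissible. So $P_d(B)$ is a product over the columns, and $U_d(M,B)$ is the union over the columns of the upper ideals where that column lies in $U(M)$. This identifies the smash power. The rest follows from the retraction and Theorem~\ref{thm:tensor}.

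2. The inclusion follows from Theorem~\ref{thm:weak}. The inclusion of $V^*(M)-\{0\}$ in $U(M')$ lies above the map of that theorem, so it is a homotopy equivalence. Hence so is $T(M)\to T(M')$. The general case follows from part 1.

3. The homotopy colimit of the $\|U(M)\|$ is the realization of the poset of pairs $(M,Y)$ with $Y\in U(M)$. It contains the poset of Theorem~\ref{thm:AD}. Over the upper ideal generated by $M_0$, both posets retract onto $V^*(M_0)-\{0\}$ by the lowering map $(M,Y)\mapsto(M_0,\phi_{M_0}(Y))$. So they define the same spherical fibration.
\end{proof}

A group of signed permutations of $F$ that preserves $d$-admissibility acts on $T_d(M,F)$, by permuting and negating columns. The action is natural in $M$. We use two such groups.

\begin{itemize}
\item Let $d$ be odd and $F=\{0,\ldots,m-1\}$. Since $d-1$ is even, a vector has at most $d-1$ sign changes if and only if it has at most $d-1$ cyclic sign changes. So $\Z/m$ acts by rotation. If $d$ divides $m$, the subgroup of order $d$ permutes a $d$-element set $B$ freely and transitively.
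\item In the Example, the symmetry group $\Delta$ of the octagon acts. It has order $16$. Let $\Delta'$ be the subgroup of order $8$ that preserves both squares $\{\pm v_0,\pm v_2\}$ and $\{\pm v_1,\pm v_3\}$. For $i=0,1$, let $A_i\cong(\Z/2)^2$ be the stabilizer in $\Delta'$ of the line $\mathbb Rv_i$, and let $\lambda_i:A_i\to\{\pm1\}$ be its action on that line.
\end{itemize}

\subsection{Relations}

Fix a prime $p$ and an integer $k\ge1$. Let $\Sph_p$ be the $p$-complete sphere spectrum, and let $g=gl_1\Sph_p$ be its spectrum of units. For a spectrum $W$ and a finite group $\Gamma$, write $W^{B\Gamma}$ for the function spectrum $F(\Sigma^\infty B\Gamma_+,W)$. Put
$$h(\Gamma)=\pi_k(g^{B\Gamma}).$$
These groups have pullbacks along homomorphisms and transfers along inclusions. The group $h(1)$ is the $p$-primary part of $\pi_k^s$. We denote an element of $h(1)$ and its pullback to any $h(\Gamma)$ by the same letter.

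Call $x\in h(1)$ \textbf{matroidal} if it is the $p$-primary component of an element of the image of $\sigma_*$, for some $r$. It then comes from a map $f:S^{k+1}\to\|\MacP(r,n)\|$ with $n$ finite.

Let $\pic$ be the spectrum of invertible spectra under smash product. Its zeroth space is $\Z\times BG$, and its transfers are given by fiberwise smash products. If $\Gamma$ acts on $T_d(M,F)$ as above, Proposition~\ref{prop:functor} gives a class in $\pic^0(\|\MacP(r,n)\|\times B\Gamma)$. Pull this class back along $f$ and take its component on the top cell of $S^{k+1}$. After completing the sphere at $p$, we get an element of $h(\Gamma)$. This procedure commutes with pullbacks and transfers in $\Gamma$. It takes $T(M)$ to $x$.

\begin{prop}\label{prop:relations}
Let $x$ be matroidal.
\begin{enumerate}
\item If $p$ is odd and $a,b\ge1$, then $\tr_1^{\Z/p^a}x$ is the restriction of an element of $h(\Z/p^{a+b})$.
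\item If $p=2$, there are $u\in h(\{\pm1\})$ and $y\in h(\Delta)$ such that $u$ restricts to $x$ and
$$\res_{\Delta'}\,y=\tr_{A_0}^{\Delta'}\lambda_0^*u=\tr_{A_1}^{\Delta'}\lambda_1^*u.$$
\item If $p=2$ and $A=(\Z/2)^2$ has subgroups $K_1,K_2,K_3$ of order $2$, then
$$\tr_1^Ax-\sum_{i=1}^3\tr_{K_i}^Ax+2x=0.$$
\end{enumerate}
\end{prop}

\begin{proof}
1. Take $d=p^a$ and $m=p^{a+b}$ in the first family of symmetries. By Proposition~\ref{prop:functor}, the class of $T_d(M,F)$ restricts on $\Z/p^a$ to the class of $T(M)^{\wedge B}$. This is the transfer of $x$.

2. Let $u$ be the class of $T(M)$ with the action of negation, and let $y$ be the class of $T_2(M,F)$ for the octagon. Apply Proposition~\ref{prop:functor} to $B=\{0,2\}$ and to $B=\{1,3\}$. The group $\Delta'$ permutes the two lines of each transitively, with stabilizers $A_0$ and $A_1$ respectively.

3. Take $A=A_0$, and let $K_3$ be generated by $-I$. Let $\chi_i$ be the character of $A$ with kernel $K_i$. The group $A$ acts on the lines $\mathbb Rv_0$ and $\mathbb Rv_2$ by $\chi_1$ and $\chi_2$, in some order. It interchanges $\mathbb Rv_1$ and $\mathbb Rv_3$, with stabilizer $K_3$ acting by negation. Restricting part 2 to $A$ therefore gives
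\begin{equation}\label{eq:had}
\chi_1^*u+\chi_2^*u=\tr_{K_3}^Au.
\end{equation}
Restricting further to $K_1$ gives $x+u=\tr_1^{\{\pm1\}}x$. Pulling this back along $\chi_i$ gives $\tr_{K_i}^Ax=x+\chi_i^*u$. By \eqref{eq:had},
$$\tr_1^Ax=\tr_{K_3}^A(x+u)=x+\chi_1^*u+\chi_2^*u+\chi_3^*u,$$
and the relation follows.
\end{proof}

\section{The image of $J$}\label{sec:J}

The results from homotopy theory used here are collected in Section~\ref{sec:tools}. In particular, the identity component $SG_p$ of $\Omega^\infty g$ splits as $J_p\times C_p$, where $C_p$ is the \emph{cokernel of $J$} space. The plan is to find an operation on $h(1)$ that kills every matroidal class and is injective on $\pi_kC_p$.

Let $\Gamma$ be an abelian $p$-group. The space $\Omega^\infty(g^{B\Gamma})$ is a union of components of $\Omega^\infty(\Sph_p^{B\Gamma})$. Subtracting $1$ identifies $h(\Gamma)$ with $\pi_k(\Sph_p^{B\Gamma})$, compatibly with restriction. By the Segal conjecture (Theorem~\ref{thm:segal}),
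$$\Sph_p^{B\Gamma}\simeq\bigvee_{K\le\Gamma}\big(\Sigma^\infty B(\Gamma/K)_+\big)^\wedge_p.$$
Let $\epsilon_\Gamma:\Sph_p^{B\Gamma}\to\Sph_p$ be the projection onto the summand $K=1$, followed by the map that collapses $B\Gamma$ to a point.

\begin{defn}
For an element $\theta=\sum_Kn_K[\Gamma/K]$ of the Burnside ring of $\Gamma$, define a homomorphism $c_\theta:h(1)\to h(1)$ by
$$c_\theta(x)=\epsilon_\Gamma\Big(\sum_Kn_K\tr_K^\Gamma x\Big).$$
\end{defn}

Here the transfers are those of $g$, not those of $\Sph_p$.

\begin{prop}\label{prop:inj}
If $p$ does not divide $n_1$, then $c_\theta$ is injective on $\pi_kC_p$.
\end{prop}

\begin{lemma}\label{lem:kill}
For each $p$ and $k$ there are $\Gamma$ and $\theta$, with $n_1=1$, such that $c_\theta(x)=0$ for every matroidal $x$.
\end{lemma}

\begin{lemma}\label{lem:KO}
Let $p=2$, $k\ge2$ and $k\equiv1,2\pmod 8$. Every matroidal $x$ has image $0$ in $\pi_kKO=\Z/2$.
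\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to show, for each $p$, that every matroidal $x$ lies in $\im J$. By Lemma~\ref{lem:KO} and Theorem~\ref{thm:split}, we can write $x=j+z$ with $j\in\im J$ and $z\in\pi_kC_p$. The class $j$ is matroidal by Theorem~\ref{thm:AD}. With $\theta$ as in Lemma~\ref{lem:kill}, we have $c_\theta(z)=c_\theta(x)-c_\theta(j)=0$. By Proposition~\ref{prop:inj}, $z=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kill}]
For $p=2$, take the relation in Proposition~\ref{prop:relations}.3.

Let $p$ be odd, and work with $p$-primary stable homotopy. Choose $b\ge 1$ with $p^bh(1)=0$. Let $t:\Sigma^\infty B(\Z/p^b)_+\to\Sph_p$ be the transfer, and let $q:\Z/p^{a+b}\to\Z/p^b$ be the quotient map. We claim that $t\circ Bq$ is zero on $\pi_k$ when $a$ is large.

On the standard cellular chains, a quotient map $\Z/p^{c+e}\to\Z/p^c$ induces multiplication by $p^{e\lfloor m/2\rfloor}$ in degree $m$. So for fixed $c$ and large $e$, it is zero on $H_m(-;\pi^s_{k-m})$ for all $2\le m\le k$. By the Atiyah--Hirzebruch spectral sequence, it then carries the image of the $m$-skeleton in $\pi_k$ into the image of the $(m-1)$-skeleton, for all these $m$. For large $a$, the map $q$ is a composite of $k$ such maps. Thus the image of $Bq$ on $\pi_k$ comes from the $1$-skeleton $S^1$. On $\Sigma^\infty S^1_+\simeq\Sph\vee\Sigma\Sph$, the components of $t$ are $p^b$ and an element of $\pi_1\Sph_p=0$. This proves the claim.

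Let $H\subset\Gamma'$ be the cyclic groups of orders $p^a$ and $p^{a+b}$, and take $\Gamma=H$ and $\theta=[H/1]$. By Proposition~\ref{prop:relations}.1, $\tr_1^Hx$ is the restriction of some $w\in h(\Gamma')$. Restriction carries the summand indexed by $K\le\Gamma'$ to the summand indexed by $K\cap H$, by a transfer. Since $\Gamma'$ is a cyclic $p$-group, $K\cap H=1$ only for $K=1$. So $c_\theta(x)$ is the image of the component $w_1\in\pi_k\Sigma^\infty B\Gamma'_+$ under
$$\Sigma^\infty B\Gamma'_+\stackrel{\tr}{\longrightarrow}\Sigma^\infty BH_+\longrightarrow\Sph_p.$$
The covering $BH\to B\Gamma'$ is pulled back from the universal cover of $B(\Gamma'/H)$. So this composite is $t\circ Bq$, and $c_\theta(x)=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:KO}]
Complete everything at $2$, and let $g'$ be the $1$-connected cover of $g$. Since $k\ge2$, we have $h(\Gamma)=\pi_k(g'^{\,B\Gamma})$. The unit $\Sph\to KO$ maps $g'$ to the $1$-connected cover of $gl_1KO$. By Adams and Priddy (\cite{AP}), the latter is equivalent as a spectrum to the $1$-connected cover of $KO$. We obtain a spectrum map $\ell:g'\to KO$, whose kernel on $\pi_k$ is that of the unit.

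By Theorem~\ref{thm:BK}, $g'$ and $\Sph$ have equivalent $K(1)$-localizations. Hence $[g',KO]\cong\pi_0KO$, compatibly with the Adams operation $\psi^3$. It follows that $\psi^3\ell=\ell$.

All irreducible representations of $\Delta$, $\Delta'$, $A_i$ and $\{\pm1\}$ are of real type. For each of these groups $\Gamma$, the completion theorem (\cite{AS}) gives $\pi_k(KO^{B\Gamma})=RO(\Gamma)/2$. So $\ell$ gives maps $h(\Gamma)\to RO(\Gamma)/2$. They commute with pullback, carry transfer to induction, and take values fixed by $\psi^3$.

Suppose $\ell(x)\ne0$, and take $u,y$ as in Proposition~\ref{prop:relations}.2. Write $\ell(u)=\alpha+\beta\lambda$, where $\lambda$ is the sign character. Then $\alpha+\beta=1$. If $V$ is the standard representation of $\Delta'$, then for $i=0,1$,
$$\res_{\Delta'}\,\ell(y)=\alpha\,\mathrm{Ind}_{A_i}^{\Delta'}1+\beta V.$$
The subgroups $A_0$ and $A_1$ are distinct and of index $2$, so the two induced representations differ modulo $2$. Hence $\alpha=0$ and $\beta=1$.

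The irreducible representations of $\Delta$ are four characters and three planes $V_1,V_2,V_3$, where the basic rotation acts on $V_j$ through the angle $j\pi/4$. The planes $V_1$ and $V_3$ restrict to $V$. The other five restrict to sums of characters. The operation $\psi^3$ interchanges $V_1$ and $V_3$ and fixes the other five. So $V$ has coefficient $0$ modulo $2$ in the restriction of any $\psi^3$-fixed class. This contradicts $\beta=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inj}]
View $\theta$ as a stable map $\Sigma^\infty B\Gamma_+\to\Sph$. It induces $\theta^*:W\to W^{B\Gamma}$ for every spectrum $W$. The homomorphism $c_\theta$ is induced by the map of pointed spaces
$$c:SG_p\stackrel{\theta^*}{\longrightarrow}\Omega^\infty(g^{B\Gamma})\stackrel{-1}{\longrightarrow}\Omega^\infty(\Sph_p^{B\Gamma})\stackrel{\epsilon_\Gamma}{\longrightarrow}\Omega^\infty\Sph_p.$$

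\emph{Step 1: $\Phi_n(c)$ is an equivalence for every $n\ge2$.} Here $\Phi_n$ is the Bousfield--Kuhn functor of Theorem~\ref{thm:BK}. Write $L=L_{T(n)}$. Applying $\Phi_n$ to subtraction of $1$ gives equivalences $Lg\simeq L\Sph$ and $L(g^{B\Gamma})\simeq L(\Sph_p^{B\Gamma})$. Through them, $L\theta^*$ becomes an element
$$w=(w_K)\in\pi_0L(\Sph_p^{B\Gamma})=\bigoplus_K\pi_0L\Sigma^\infty B(\Gamma/K)_+,$$
and $\Phi_n(c)\in\pi_0L\Sph$ is the image of $w_1$ under the collapse of $B\Gamma$.

The canonical map $\Phi_n\Map(B\Gamma,Y)\to(\Phi_nY)^{B\Gamma}$ is natural in the pointed space $Y$. For $Y=\Omega^\infty W$ it is the canonical map $L(W^{B\Gamma})\to(LW)^{B\Gamma}$. The composite of the latter with $L\theta^*$ is the map $\theta^*$ for $LW$. Apply this with $W=g$, and use naturality for the map $\Omega^\infty g\to\Omega^\infty\Sph_p$ that subtracts $1$. It follows that $w$ maps to $\theta$ in $\pi_0(L\Sph)^{B\Gamma}$.

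Now pass to Morava $E$-theory $\mathcal E$ of height $n$. Each $w_K$ defines an $\mathcal E^0$-linear functional $\beta_K$ on $\mathcal E^0(B(\Gamma/K))$. With $\tau_K$ as in Theorem~\ref{thm:segal}, we have shown that
\begin{equation}\label{eq:theta}
\theta=\sum_K(\beta_K\otimes\mathrm{id})(\tau_K)\quad\mbox{in }\mathcal E^0(B\Gamma).
\end{equation}
By Theorem~\ref{thm:HKR}, both sides are functions on $\Gamma^n$. Apply the functional $I(\varphi)=|\Gamma|^{-1}\sum_{\gamma\in\Gamma^n}\varphi(\gamma)$.

The function $[\Gamma/K]$ equals $|\Gamma/K|$ on $K^n$ and vanishes elsewhere. So $I([\Gamma/K])=|K|^{n-1}$. The function $\tau_K$ on $(\Gamma/K)^n\times\Gamma^n$ equals $|\Gamma/K|$ on the graph of the quotient map and vanishes elsewhere. So $(\mathrm{id}\otimes I)(\tau_K)$ is the constant function $|K|^{n-1}$. Thus \eqref{eq:theta} gives
$$\sum_Kn_K|K|^{n-1}=\sum_K|K|^{n-1}\beta_K(1)\quad\mbox{in }\mathcal E^0.$$
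Since $n\ge2$, the terms with $K\neq1$ are divisible by $p$. So $\beta_1(1)\equiv n_1\pmod p$, and $\beta_1(1)$ is a unit in the local ring $\mathcal E^0$. This is the image of $\Phi_n(c)$, so Lemma~\ref{lem:unit} completes the step.

\emph{Step 2: injectivity.} Adding $1$ lets us regard $c$ as a self-map of $SG_p$. Let $\bar c:C_p\to C_p$ be the inclusion, followed by $c$, followed by the projection. For $n\geq2$ we have $\Phi_nJ_p\simeq0$, so $\Phi_n(\bar c)$ is an equivalence by Step 1. It is an equivalence for $n=1$ too, since $\Phi_1C_p\simeq0$.

Suppose $z\in\pi_kC_p$ and $c_\theta(z)=0$. We may assume $k\ge6$, as $C_p$ is $5$-connected. Let $N$ be the homotopy fiber of $\bar c$ on the $(k-1)$-connected cover of $C_p$. Then $z$ lifts to $\pi_kN$. The space $N$ is $(k-2)$-connected, its homotopy groups are finite $p$-groups, and $\Phi_nN\simeq0$ for all $n\ge1$. By Lemma~\ref{lem:acyclic}, the composite
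$$N\to SG_p\simeq\Omega^\infty_0\Sph_{(p)}\to\Omega^\infty L_{k-2}\Sph$$
is null. So $z$ vanishes in $\pi_kL_{k-2}\Sph$. By Lemma~\ref{lem:ANSS}, $z=0$.
\end{proof}

\section{Smooth structures}

A closed manifold $Y$ has a stable tangent spherical fibration $Y\to BG$. It is the inverse of the Spivak fibration, so it depends only on the homotopy type of $Y$. The next definition isolates the bundle-theoretic part of MacPherson's combinatorial differential structures.

\begin{defn}
A rank $r$ \textbf{matroid structure} on $Y$ is a lift of $Y\to BG$ through $\sigma:\|\MacP(r,\infty)\|\to BG$. Two are \textbf{equivalent} if they are homotopic through lifts.
\end{defn}

By Theorem~\ref{thm:AD}, a smooth $k$-manifold has a matroid structure of each rank $r\ge k$. In particular, an oriented homotopy $k$-sphere $\Sigma$ gives a matroid structure on $S^k$, by way of a degree one map $\Sigma\to S^k$.

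\begin{cor}\label{cor:exotic}
Let $r>k\ge5$. If two oriented homotopy $k$-spheres $\Sigma$ and $\Sigma'$ give equivalent rank $r$ matroid structures, then $\Sigma\#(-\Sigma')$ bounds a parallelizable manifold. If $k$ is even, then $\Sigma$ and $\Sigma'$ are diffeomorphic.
\end{cor}

\begin{proof}
We use the results of \cite{KM}. Homotopy spheres are stably parallelizable, so we can trivialize both rank $r$ tangent bundles. The two lifts are then constant maps to $\|\MacP(r,\infty)\|$, together with stable self-equivalences $x,x'\in\pi_k^s$ of the trivial fibration. Up to a common sign, $x$ and $x'$ are the framed bordism classes of $\Sigma$ and $\Sigma'$.

A homotopy of lifts gives a map $S^k\to\Omega\|\MacP(r,\infty)\|$ whose image in $\pi_k\Omega BG$ is $x-x'$. By Theorem~\ref{thm:main}, $x-x'\in\im J$. This is the condition for $\Sigma\#(-\Sigma')$ to bound a parallelizable manifold. For even $k$, only the standard sphere does so.
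\end{proof}

All homotopy $k$-spheres with $k\geq 5$ are PL homeomorphic. So the matroid structure of a smooth manifold is not determined by its PL structure. The exotic $8$-sphere is an example.

\begin{cor}
There is a closed PL manifold $Y$ such that no closed manifold homotopy equivalent to $Y$ has a matroid structure of any rank.
\end{cor}

\begin{proof}
The group $\pi_8^s$ has order $4$, and $\im J$ has order $2$ there. The map $\pi_9BPL\to\pi_9BG$ is onto, because $\pi_8(G/PL)\cong\Z$ is torsion-free (\cite{MM}). Choose a PL disk bundle over $S^9$ whose class is not in $\im J$, and let $Y$ be the double of its total space. The tangent fibration of $Y$ restricts to this class on the zero section. By Theorem~\ref{thm:main}, it does not lift through $\sigma$.
\end{proof}

Our argument leaves two questions open. It says nothing about exotic spheres that bound parallelizable manifolds, such as Milnor's $7$-spheres. It also does not show that $\sigma$ itself lifts to $BO$, which would extend Theorem~\ref{thm:main} to bases other than spheres.

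\section{Homotopy tools}\label{sec:tools}

This section states the results used in Section~\ref{sec:J} and derives three lemmas from standard theorems. As usual, $K(n)$ is Morava $K$-theory, $T(n)$ is a $v_n$-telescope, and $L_n$ is localization at $K(0)\vee\cdots\vee K(n)$.

\begin{thm}\label{thm:BK} (\cite{Bo}, \cite{Ku})
For each $n\ge1$ there is a functor $\Phi_n$ from pointed spaces to $T(n)$-local spectra with a natural equivalence $\Phi_n\Omega^\infty\simeq L_{T(n)}$. It preserves fiber sequences and is unchanged by passing to connective covers. It vanishes exactly on the spaces with trivial $v_n$-periodic homotopy groups.

Moreover, for each $n$ there is an $m$ with the following property. An $m$-connected space with trivial rational homotopy, on which $\Phi_1,\ldots,\Phi_n$ vanish, is $K(i)$-acyclic for $0\le i\le n$.
\end{thm}

For this form of the last statement, see also Section 2 of \cite{LMMT}.

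\begin{thm}\label{thm:split} (cf.\ Chapter V in \cite{May} and Chapter 5 in \cite{MM})
There is a homotopy equivalence $SG_p\simeq J_p\times C_p$ with the following properties.
\begin{enumerate}
\item $J_p$ is the fiber of a map between connective covers of $BO^\wedge_p$. Hence $\Phi_nJ_p\simeq0$ for $n\ge2$.
\item $C_p$ is $5$-connected, and $\Phi_1C_p\simeq0$.
\item The $p$-primary part of $\im J$ and the group $\pi_kC_p$ together generate $\pi_kSG_p$, except when $p=2$, $k\ge2$ and $k\equiv1,2\pmod8$. In those cases they generate the kernel of $\pi_kSG_2\to\pi_kKO$.
\end{enumerate}
\end{thm}

The vanishing of $\Phi_1C_p$ is the computation of the $v_1$-periodic stable stems by Mahowald (\cite{Mah}) and Miller (\cite{Mi}).

\begin{thm}\label{thm:segal} (\cite{Ca})
Let $\Gamma$ be a finite abelian $p$-group. For $K\le\Gamma$, let $\tau_K$ be the stable cohomotopy class on $B(\Gamma/K)\times B\Gamma$ defined by the finite set $\Gamma/K$, with action $(\bar\gamma,\gamma')\cdot s=\bar\gamma s\gamma'^{-1}$. The adjoints of the $\tau_K$ give an equivalence
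$$\bigvee_{K\le\Gamma}\big(\Sigma^\infty B(\Gamma/K)_+\big)^\wedge_p\to\Sph_p^{B\Gamma}.$$
Restriction to a subgroup $H$ carries the summand $K$ to the summand $K\cap H$, by the transfer for $H/(K\cap H)\subseteq\Gamma/K$.
\end{thm}

\begin{thm}\label{thm:HKR} (\cite{HKR})
Let $\mathcal E$ be Morava $E$-theory of height $n$. For finite abelian $p$-groups $\Gamma$, the module $\mathcal E^0(B\Gamma)$ is finitely generated and free over $\mathcal E^0$, and the K\"unneth formula holds. There is a $\mathbb Q$-algebra $R\supset\mathcal E^0$ such that $R\otimes_{\mathcal E^0}\mathcal E^0(B\Gamma)$ is naturally the ring of functions $\Gamma^n\to R$. The class of a finite $\Gamma$-set becomes the function that counts the common fixed points of $\gamma_1,\ldots,\gamma_n$.
\end{thm}

\begin{lemma}\label{lem:unit}
An element of $\pi_0L_{T(n)}\Sph$ whose image in $\mathcal E^0$ is a unit is itself a unit.
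\end{lemma}

\begin{proof}
Its cofiber $Z$ is $K(n)$-acyclic and dualizable among $T(n)$-local spectra. Take $T(n)$ to be a ring spectrum. The ring spectrum $T(n)\wedge\mathrm{End}(Z)$ is $K(m)$-acyclic for all $0\le m\le\infty$. It is therefore zero by the nilpotence theorem (\cite{HS}), and so $Z\simeq0$.
\end{proof}

\begin{lemma}\label{lem:acyclic}
Let $n\geq 1$, and let $N$ be an $n$-connected space whose homotopy groups are finite $p$-groups. If $\Phi_iN\simeq0$ for $1\le i\le n$, then every pointed map $N\to\Omega^\infty L_n\Sph$ is null.
\end{lemma}

\begin{proof}
It suffices to show that $N$ is $K(i)$-acyclic for $0\le i\le n$. By Theorem~\ref{thm:BK}, this holds for a sufficiently connected cover of $N$. We recover $N$ from that cover by finitely many fibrations with bases $K(\pi_jN,j)$, where $j>n$. These bases are $K(i)$-acyclic by \cite{RW}. A fibration with acyclic fiber and base has acyclic total space.
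\end{proof}

\begin{lemma}\label{lem:ANSS}
For $k\ge6$, the map $\pi_k\Sph_{(p)}\to\pi_kL_{k-2}\Sph$ is injective.
\end{lemma}

\begin{proof}
Let $W_n$ be the fiber of $\Sph_{(p)}\to L_n\Sph$. Each of the $n+1$ maps
$$W_n\to W_{n-1}\to\cdots\to W_0\to\Sph_{(p)}$$
is zero in $BP$-homology (cf.\ Chapters 7 and 8 in \cite{Ra92}). So an element of the kernel has Adams--Novikov filtration $s\ge k-1$ (cf.\ Theorem 2.3.4 in \cite{Ra86}).

The $E_2$-term vanishes unless $s+k$ is even and $k\ge(2p-3)s$. This leaves only $p=2$ and $s=k$, where the $E_2$-term is generated by $\alpha_1^k$. That class is represented by $\eta^k=0$, so it is zero in $E_\infty$.
\end{proof}

\end{document}
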